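\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{\bf Gaussian Fluctuations of Level Spacings via Dunkl Heat Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\d{\textup{d}}
\def\one{\mathbf{1}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cD{\mathcal{D}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Av}{Av}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\maketitle

\begin{abstract}
The gradient of the Dyson Brownian motion semigroup evolves by a Dunkl heat flow of type $A$. We use this fact to prove a functional central limit theorem for the empirical distribution of bulk level spacings in the Gaussian $\beta$-ensemble, for every $\beta>0$. The convergence is uniform on the half-line, it holds on macroscopic and mesoscopic windows, and the limit is a nondegenerate Gaussian process depending only on $\beta$. The same limit appears for Wigner matrices with smooth entries. Soshnikov proved such a theorem for the classical compact groups in 1998. To our knowledge the non-determinantal case was open, even for the Gaussian orthogonal ensemble. The main tools are dimension-free square function estimates and a Bakry--\'Emery inequality for the full Dunkl carr\'e du champ.
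\end{abstract}

\section{Introduction and main results}
This section introduces the Dunkl Laplacian of type $A$ and its log-gas, states our results, and then compares them with earlier work. See \cite{Ro03} for background on Dunkl operators and \cite{Fo} for log-gases.

Fix $\beta>0$ and put $\kappa=\beta/2$. For $x\in\R^n$, write $x_{ij}=x_i-x_j$ and $\partial_{ij}=\partial_i-\partial_j$, and let $r_{ij}$ exchange the coordinates $i$ and $j$. The Dunkl Laplacian of the root system $\{e_i-e_j: i\ne j\}$ and its carr\'e du champ are
\begin{align*}
\Delta_\kappa f&=\Delta f+\beta\sum_{i<j}\Big(\frac{\partial_{ij}f}{x_{ij}}-\frac{f-f\circ r_{ij}}{x_{ij}^2}\Big),\\
\Gamma(f)&=|\nabla f|^2+\kappa\sum_{i<j}\frac{(f-f\circ r_{ij})^2}{x_{ij}^2}.
\end{align*}
The heat flow $H_\kappa(t)=e^{t\Delta_\kappa}$ is Markovian and acts continuously on the Schwartz space. Set
$$\omega=\frac{\beta}{2n},\qquad U(x)=\frac\omega2|x|^2-\beta\sum_{i<j}\log|x_{ij}|,$$
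and let $\nu$ be the probability measure with density proportional to $e^{-U}$. The formula
$$P_tf(x)=\Big(H_\kappa\Big(\frac{1-e^{-2\omega t}}{2\omega}\Big)f\Big)(e^{-\omega t}x)$$
defines a symmetric Markov semigroup on $L^2(\nu)$. Its generator $\cL=\Delta_\kappa-\omega x\cdot\nabla$ has an orthonormal basis of polynomial eigenfunctions, and its Dirichlet form is $\int\Gamma(f)\,\d\nu$; see \cite{Ro98,Ro03}.

Let $x$ have law $\nu$, and arrange its coordinates so that $x_1<\dots<x_n$. The points $\lambda_j=x_j/n$ form the \emph{Gaussian $\beta$-ensemble}.

\begin{example}
For $\beta=1,2,4$, the $\lambda_j$ are the eigenvalues of the Gaussian orthogonal, unitary and symplectic ensembles. For every $\beta$, the restriction of $P_t$ to symmetric functions is the semigroup of Dyson Brownian motion.
\end{example}

Let $\varrho(E)=(2\pi)^{-1}\sqrt{(4-E^2)^+}$, and define $\gamma_j$ by $\int_{-2}^{\gamma_j}\varrho=j/n$. The unfolded spacings and their logarithms are
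$$s_j=n\varrho(\gamma_j)(\lambda_{j+1}-\lambda_j),\qquad y_j=\log s_j .$$
A \emph{bulk window} is a sequence of integer intervals $I=I_n$ such that, for some $c>0$ and all large $n$,
$$I\subset[cn,(1-c)n],\qquad N:=|I|\ge n^c .$$
We study the fluctuation process of the empirical spacing distribution,
$$\xi_n(s)=\frac1{\sqrt N}\sum_{j\in I}\big(\one_{\{s_j\le s\}}-\P(s_j\le s)\big),\qquad s\in[0,\infty].$$

Let $(\mathsf s_k)_{k\in\mathbb Z}$ be the stationary sequence of gaps under the Palm measure of the ${\rm Sine}_\beta$ process \cite{VV09}, scaled to have intensity one. For $F:\R^m\to\R$, write
$$F_j=F(y_j,\dots,y_{j+m-1}),\qquad \mathsf F_k=F(\log\mathsf s_k,\dots,\log\mathsf s_{k+m-1}),$$
$$\sigma_L^2(F)=\frac1L\Var\Big(\sum_{k=1}^L\mathsf F_k\Big).$$
A subset of $\R^m$ is \emph{negligible} if it is a null set for the law of $(\log\mathsf s_1,\dots,\log\mathsf s_m)$. Our main result is the following.

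\begin{theorem}\label{main}
Let $\beta>0$, and let $I$ be a bulk window.
\begin{itemize}
\item[(1)] The process $\xi_n$ converges in distribution, in the Skorokhod space over the compact interval $[0,\infty]$, to a centered Gaussian process $\xi^\beta$ with continuous paths and covariance
$$\E[\xi^\beta(s)\xi^\beta(s')]=\lim_{L\to\infty}\frac1L\Cov\Big(\sum_{k=1}^L\one_{\{\mathsf s_k\le s\}},\sum_{k=1}^L\one_{\{\mathsf s_k\le s'\}}\Big).$$
This limit exists, and it is strictly positive when $0<s=s'<\infty$.
\item[(2)] Let $F:\R^m\to\R$ be bounded, Lipschitz, and of class $C^1$ outside a closed negligible set. Then $\sigma^2(F):=\lim_{L\to\infty}\sigma_L^2(F)$ exists, and $N^{-1/2}\sum_{j\in I}(F_j-\E F_j)$ converges in distribution to $\mathcal N(0,\sigma^2(F))$.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] The Kolmogorov--Smirnov statistic $\sup_s|\xi_n(s)|$ converges in distribution, and the proof shows that it is bounded in $L^2$. So the expected Kolmogorov distance between the empirical spacing distribution and its mean is asymptotic to $c_\beta N^{-1/2}$, with $c_\beta>0$.
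\item[(ii)] The pair $(\mathsf s_0,\mathsf s_1)$ has a density, by Lemma \ref{positive}. Hence part (2) applies to $F(y,y')=e^{-|y-y'|}$, that is, to the ratio of the smaller to the larger of two consecutive spacings.
\item[(iii)] As in \cite{So}, we center by the expectation. We do not estimate how fast the expectation converges, and we do not treat the spectral edges.
\end{itemize}
\end{remark}

By a \emph{smooth Wigner matrix} we mean a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix $W$ of the following kind. The real coordinates of $\sqrt n\,W$ on and above the diagonal are independent and centered, with the same variances as in the Gaussian ensemble. They have one fixed law on the diagonal and one off it. Both laws are subgaussian and have densities $e^{-V}$, where $V$ is smooth and each of its derivatives grows at most polynomially.

\begin{corollary}\label{wigner}
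Theorem \ref{main}(1) holds for the eigenvalues of a smooth Wigner matrix, with the same limit $\xi^\beta$.
\end{corollary}

The histogram of spacings is the usual means of comparing a spectrum with random matrix theory, and its first-order behavior is well understood. Katz and Sarnak \cite{KS} proved convergence in Kolmogorov distance for the classical compact groups, and Schubert and Venker \cite{SV} obtained polynomial rates for unitary invariant ensembles. For universality of the gap distribution, see \cite{ESY,BEY,EY}. The closest result to ours is the functional central limit theorem of Soshnikov \cite{So} for the classical compact groups. Its proof relies on determinantal formulas for the correlation functions. For general $\beta$, recent work on ${\rm Sine}_\beta$ gives polynomial decay of correlations \cite{DM}, the leading asymptotics of the pair correlation \cite{As}, and tail triviality \cite{AS}. Decay of gap correlations in Riesz gases is proved in \cite{Bou}. We know of no earlier central limit theorem for the spacing distribution of a log-gas with $\beta\ne2$, or of a non-Gaussian Wigner matrix.

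Our method starts from the work of Li and Zhao \cite{LZ}. They obtain dimension-free square function estimates by working with the whole of $\Gamma$, reflection differences included, and by writing $\Gamma_2$ as a sum of squares for the group $\mathbb Z_2^d$. We apply this idea to vector fields in type $A$. There the reflection differences of a field $u$ are the quotients $(u_i-u_j)/x_{ij}$, which include the derivatives of the $y_j$ along $u$. The sum of squares contains the second divided differences of $u$, and this shows that large times contribute little to the square function of a spacing statistic. We then prove that the contribution of bounded times concentrates, which forces a Gaussian limit.

Several other ideas are borrowed. Formula \eqref{HS} is the Helffer--Sj\"ostrand representation \cite{HS}. Erd\H os and Yau \cite{EY} applied it to gaps for $\beta\ge1$, with a De Giorgi--Nash--Moser estimate in the role played here by curvature. Deducing normality from the concentration of a carr\'e du champ is Stein's method as used in \cite{Ch}, and in \cite{LLW} for linear statistics. Convexity in the gap variables is combined with entropy bounds in \cite{ESY,BEY,EHL}, as it is in our Lemma \ref{local}.

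Section 2 contains the estimates on the Dunkl flow, and Section 3 the local estimates on the ensemble. Parts (2) and (1) of Theorem \ref{main} are proved in Sections 4 and 5, respectively. The curvature computation is deferred to Section 6. Throughout, $n$ is large. Constants may depend on $\beta$, on the constant $c$ of the window and on fixed test functions, but not on $n$.

\section{Square function estimates for the Dunkl flow}
Here we establish three estimates whose constants do not depend on the dimension.

We identify functions on the chamber $\{x_1<\dots<x_n\}$ with symmetric functions on $\R^n$. A \emph{field} is a map $u:\R^n\to\R^n$ commuting with all permutations, and it too is determined by its values on the chamber. Put $\<u,v\>=\E[u\cdot v]$ and $\|u\|^2=\<u,u\>$. The divided differences
$$u[i,j]=\frac{u_i-u_j}{x_{ij}},\qquad u[i,j,l]=\frac{u[i,l]-u[i,j]}{x_{lj}}$$
are symmetric in their indices. Since $r_{ij}$ exchanges $u_i$ and $u_j$ and fixes the other components,
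\begin{equation}\label{Gamma}
\Gamma(u):=\sum_j\Gamma(u_j)=\sum_j|\nabla u_j|^2+\beta\sum_{i<j}u[i,j]^2 .
\end{equation}
Let $A=\omega-\cL$ and $Q_t=e^{-tA}=e^{-\omega t}P_t$ act componentwise on fields. Then $Q_t$ preserves componentwise positivity, and $Q_t\one\le\one$. With $\cD=\Delta-\nabla U\cdot\nabla$, we have
$$Au=-\cD u+(\Hess U)u,\qquad u\cdot(\Hess U)u=\beta\sum_{i<j}u[i,j]^2+\omega|u|^2 .$$
The quadratic form of $A$ is $\cE(u)=\E\Gamma(u)+\omega\|u\|^2$. Polynomial fields form a core that is invariant under $Q_t$. Functions and fields that are Lipschitz on $\R^n$ belong to the form domains, by mollification and truncation.

For symmetric polynomials, $\cL f=\cD f$ and $\nabla\cL f=-A\nabla f$. By density, symmetric functions $f,g$ in the form domain satisfy
\begin{equation}\label{HS}
\nabla P_tf=Q_t\nabla f,\qquad \Cov(f,g)=\int_0^\infty\<\nabla f,Q_t\nabla g\>\,\d t .
\end{equation}
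In particular, for $T\ge0$, the variance of $P_Tf$ is given by the tail of the square function of $f$:
\begin{equation}\label{dual}
\Var(P_Tf)=2\int_T^\infty\|Q_t\nabla f\|^2\,\d t=\sup_{u\ne0}\frac{\<\nabla f,Q_Tu\>^2}{\cE(u)} .
\end{equation}
The supremum may be taken over the form domain or over polynomial fields. We also use the Brascamp--Lieb inequality \cite{BL}. If a probability measure on the chamber has density $e^{-V}$ with $\Hess V>0$, then bounded locally Lipschitz functions satisfy
\begin{equation}\label{BL}
\Var(f)\le\E\big[\nabla f\cdot(\Hess V)^{-1}\nabla f\big].
\end{equation}

The first estimate is a curvature inequality in the sense of \cite{BE}. It is proved in Section 6.

\begin{proposition}\label{curv}
Every polynomial field $u$ satisfies
$$\E\sum_j\|\Hess u_j\|_{\rm HS}^2+3\beta^2\,\E\sum_{i<j<l}u[i,j,l]^2\le\|Au\|^2 .$$
\end{proposition}

The second estimate needs a pointwise bound on Hessians.

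\begin{lemma}\label{convex}
Let $f$ be a symmetric Schwartz function with $\|\Hess f\|_{\rm op}\le K$ on $\R^n$. Then, for all $t\ge0$ and $i\neq j$,
$$\|\Hess P_tf\|_{\rm op}\le K,\qquad |(\nabla P_tf)[i,j]|\le K .$$
\end{lemma}
\begin{proof}
Let $\varepsilon>0$ and $h=h_t=H_\kappa(t)f+\frac12(K+\varepsilon+\varepsilon t)|x|^2$. We claim that $\Hess h_t>0$ for all $t$. The Hessian of $H_\kappa(t)f$ vanishes at infinity, locally uniformly in $t$. If the claim fails, there are therefore a first time $t>0$, a point $x$ and a unit vector $v$ such that $h_t$ is convex, $\partial_v^2h_t(x)=0$ and
\begin{equation}\label{touch}
0\ge\partial_t\partial_v^2h(x)=\varepsilon+\partial_v^2\Delta h(x)+\beta\sum_{i<j}\partial_v^2\Big(\frac{\partial_{ij}h}{x_{ij}}\Big)(x).
\end{equation}
Since $\partial_v^2h$ has a minimum at $x$, we have $\partial_v^2\Delta h(x)\ge0$.

Fix $i<j$ and take orthonormal coordinates $(z,z')$ with $z=x_{ij}/\sqrt2$. Then $\partial_{ij}h/x_{ij}=\partial_zh/z$, and $h$ is even in $z$. For $k\ge2$, the function $\tilde h(Z,z')=h(|Z|,z')$ is smooth and convex on $\R^k\times\R^{n-1}$. On the subspace $Z=(z,0,\dots,0)$ it equals $h$, and there $\Delta\tilde h=\Delta h+(k-1)\partial_zh/z$. As $\partial_v^2\tilde h$ also has a minimum at $x$,
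$$\partial_v^2\Delta h(x)+(k-1)\,\partial_v^2(\partial_zh/z)(x)\ge0 .$$
Letting $k\to\infty$ shows that each term of the sum in \eqref{touch} is nonnegative. This is a contradiction, and the claim follows.

Let $\varepsilon\to0$ and apply the result to $\pm f$. This gives the first bound, because $e^{-\omega t}\le1$. The second follows from the first, since $\partial_{ij}P_tf$ vanishes on $\{x_{ij}=0\}$.
\end{proof}

\begin{proposition}\label{conc}
Let $f$ be symmetric and smooth on $\R^n$, with $f$ and $\nabla f$ bounded. Assume that $\|\Hess f\|_{\rm op}\le K$, and that $\|(\Hess f)v\|\le K\cE(v)^{1/2}$ for all polynomial fields $v$. Then
$$\Var(\nabla f\cdot\nabla P_tf)^{1/2}\le K(2+\sqrt{2t})\,\|\nabla f\|,\qquad t\ge0 .$$
\end{proposition}
\begin{proof}
Multiplying $f$ by a radial cut-off at scale $R$ changes $K$ by $o(1)$ as $R\to\infty$, since $\omega\|v\|^2\le\cE(v)$. By \eqref{HS} and Fatou's lemma, we may thus assume that $f$ has compact support.

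Let $M_\tau=\Hess P_\tau f$ and $u_\tau=\nabla P_\tau f$. Differentiating $\partial_\tau P_\tau f=\cD P_\tau f$ twice on the chamber gives
\begin{align*}
\partial_\tau M_\tau={}&\cD M_\tau-(\Hess U)M_\tau-M_\tau\Hess U\\
&+2\beta\sum_{i<j}\frac{u_\tau[i,j]}{x_{ij}^2}(e_i-e_j)\otimes(e_i-e_j).
\end{align*}
For polynomial fields $v,w$, put $v_\tau=Q_{t-\tau}v$ and $w_\tau=Q_{t-\tau}w$. In $\partial_\tau(w_\tau\cdot M_\tau v_\tau)$, the terms containing $\Hess U$ cancel pointwise. We integrate the term containing $\cD M_\tau$ by parts. This is allowed because $e^{-U}$ vanishes on the walls and $|\nabla U|e^{-U}$ is locally integrable. The result is
$$\frac{\d}{\d\tau}\<w_\tau,M_\tau v_\tau\>=2\E\Big[\sum_l\partial_lw_\tau\cdot M_\tau\partial_lv_\tau+\beta\sum_{i<j}u_\tau[i,j]\,v_\tau[i,j]\,w_\tau[i,j]\Big].$$
By Lemma \ref{convex} and \eqref{Gamma}, the right side is at most $2K\cE(v_\tau)^{1/2}\cE(w_\tau)^{1/2}$ in absolute value. We have $\cE(v_\tau)\le\cE(v)$, and the square function identity $\int_0^\infty\cE(Q_\tau w)\,\d\tau=\frac12\|w\|^2$. Integration over $[0,t]$ therefore yields
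$$|\<w,M_tv\>|\le K(1+\sqrt{2t})\,\|w\|\,\cE(v)^{1/2}.$$
By density this holds for $w=\nabla f$. Since $\nabla(\nabla f\cdot u_t)=M_0u_t+M_t\nabla f$ and $\|u_t\|\le\|\nabla f\|$, the assertion follows from \eqref{dual} with $T=0$.
\end{proof}

The third estimate comes from Stein's argument for $p\le2$; compare \cite[Proposition 2.3]{LZ}.

\begin{lemma}\label{L4}
There is an absolute constant $C$ such that $\|f-P_tf\|_4\le C\sqrt t\,\big\||\nabla f|\big\|_4$ for all symmetric Lipschitz functions $f$.
\end{lemma}
\begin{proof}
Let $p=4/3$. Let $g$ be symmetric and bounded with $\inf g>0$, and put $v=P_\tau g$. The analyticity theorem for symmetric Markov semigroups \cite[Chapter III, Theorem 1]{St} gives $\|\cL v\|_p\le C\tau^{-1}\|g\|_p$, with an absolute constant. Hence
$$(p-1)\E[v^{p-2}|\nabla v|^2]=-\E[v^{p-1}\cL v]\le C\tau^{-1}\|g\|_p^p .$$
H\"older's inequality gives $\||\nabla P_\tau g|\|_p\le C\tau^{-1/2}\|g\|_p$. By taking differences, this extends to all bounded symmetric $g$. Now use duality in $\E[(f-P_tf)g]=\int_0^t\<\nabla f,\nabla P_\tau g\>\,\d\tau$.
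\end{proof}

\section{Local estimates in the bulk}
This section collects what we need about the particles near $x_j$, on average over $j\in I$. Write $\Av=N^{-1}\sum_{j\in I}$ and $G_r(z)=\sum_l(x_l-z-{\rm i}r)^{-1}$. We use three known results, each valid for every $\beta>0$. Let $\mathcal K\subset(-2,2)$ be compact.
\begin{itemize}
\item[(a)] \emph{Local law} \cite[Theorem 1.1]{BMP}. Let $m_{\rm sc}$ be the Stieltjes transform of $\varrho$. For $q\ge1$, $z/n\in\mathcal K$ and $1\le r\le\sqrt n$, we have $\|G_r(z)-m_{\rm sc}((z+{\rm i}r)/n)\|_q\le C_q/r$.
\item[(b)] \emph{Rigidity} \cite[Theorem 3.1]{BEY}. Let $c,\varepsilon,q>0$. With probability $1-O(n^{-q})$, we have $|x_j-n\gamma_j|\le n^\varepsilon$ for all $j\in[cn,(1-c)n]$.
\item[(c)] \emph{Local convergence} \cite[Theorem 1]{VV09}. If $z_n/n\in\mathcal K$, then $\{\varrho(z_n/n)(x_j-z_n)\}_j$ converges in distribution to the simple stationary point process ${\rm Sine}_\beta$.
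\end{itemize}
Put $\rho_{j,r}=1+\omega|x_j|+|G_r(x_j)|$ and $\rho_j=\rho_{j,1}$. Taking imaginary parts, we see that for $r\ge1$,
\begin{equation}\label{count}
\sum_l\frac r{r^2+x_{lj}^2}\le\rho_{j,r},\qquad \#\{l:|x_{lj}|\le r\}\le\min\{2r\rho_{j,r},\,2r^2\rho_j\}.
\end{equation}

\begin{lemma}\label{moments}
For $q\ge1$ and $1\le r\le\sqrt n$, we have $\Av\E[\rho_{j,r}^q+s_j^q]\le C_q$.
\end{lemma}
\begin{proof}
The moments of $|x|$ are polynomially bounded in $n$, and $|G_r|\le n$. So we may work on the event in (b), with $\varepsilon$ small. On it, $\omega|x_j|\le C$, and the unit neighborhoods of $x_j$ and $x_{j+1}$, $j\in I$, lie in a deterministic interval $J$ of length at most $CN$ on which (a) applies.

If $|z-x_j|\le1$, then $|G_r(x_j)-G_r(z)|\le2\,{\rm Im}\,G_r(z)$. Hence
$$\sum_{j\in I}|G_r(x_j)|^q\le C_q\int_J|G_1(z)|\,|G_r(z)|^q\,\d z,$$
and (a) gives the bound on $\rho_{j,r}$.

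If $z$ is at distance at least $r/4$ from all particles, then ${\rm Im}\,G_{\sqrt r}(z)\le17r^{-1/2}\,{\rm Im}\,G_r(z)$. For large $r\le\sqrt n$, this has probability $O(r^{-q})$ for every $q$, by (a). Integrating over $z\in J$ gives $\Av\P(x_{j+1}-x_j\ge r)\le C_qr^{-q}$. Gaps larger than $\sqrt n$ are excluded by (b).
\end{proof}

Fix $j$. For a function $g$ with $g(0)=0$, put $Z_g=\sum_lg(x_{lj})\partial_l$ and
$$D_g=\sum_{l\ne j}g'(x_{lj})+\beta\sum_{k<l}\frac{g(x_{kj})-g(x_{lj})}{x_{kl}}-\omega\sum_lg(x_{lj})x_l .$$
In both cases of the next lemma, the coefficients of $Z_g$ extend smoothly to the closed chamber. Thus $\E[Z_gf]=-\E[fD_g]$ whenever $f$ is locally Lipschitz there, with $f$ and $\nabla f$ of polynomial growth.

\begin{lemma}\label{div}
Let $R\ge1$, and let $g$ be supported in $[-R,R]$, with $g(0)=0$, $|g|\le R$, and $|g'|\le1$ away from $0$. If $g$ is smooth, then $|D_g|\le CR^5\rho_j^2$. If $g=h\one_{(0,\infty)}$ with $h\ge0$ smooth, then $D_g\ge-CR^5\rho_j^2$.
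\end{lemma}
\begin{proof}
Call $l$ near if $|x_{lj}|\le2R$, and far otherwise. By \eqref{count}, there are at most $CR^2\rho_j$ near indices. This controls the first and last sums in $D_g$. The quotient for a pair of near indices has absolute value at most $1$. The only exception is $k\le j<l$ in the second case, and then the quotient is nonnegative.

For $|z|\le R$ and $|z'|>2R$, we have
$$\Big|\frac1{z'-z}-\frac{z'}{1+z'^2}\Big|\le\frac{3R}{1+z'^2}.$$
Comparison with ${\rm Re}\,G_1(x_j)$ gives $|\sum_{l\ {\rm far}}x_{kl}^{-1}|\le CR^2\rho_j$ whenever $|x_{kj}|\le R$. The remaining pairs therefore contribute at most $CR^5\rho_j^2$ in absolute value.
\end{proof}

\begin{lemma}\label{density}
For $0<\delta\le1$, $s\ge0$, $a\in\R$ and $p\ge0$,
\begin{gather}
\Av\P(|s_j-s|\le\delta)\le C\delta^{9/10},\label{dens1}\\
(1+e^a)^p\,\Av\E\big[\rho_j^p\one_{\{|y_j-a|\le\delta\}}\big]\le C_p\,\delta^{9/10}e^{-|a|/2}.\label{dens2}
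\end{gather}
\end{lemma}
\begin{proof}
Let $R\ge1$, and let $J\subset[0,R]$ be an interval. Define $f$ by $f(0)=0$ and $f'=\one_J-|J|\one_{[R,R+1]}$, so that $0\le f\le|J|$. Use the second case of Lemma \ref{div}, with $h=1$ on $[0,R+1]$. It gives
$$\P(x_{j+1}-x_j\in J)\le|J|-\E[f(x_{j+1}-x_j)D_g]\le CR^5|J|\,\E\rho_j^2 .$$
So the average density of $s_j$ at $s$ is at most $C(1+s)^5$. By Lemma \ref{moments}, the left side of \eqref{dens1} is at most $C_q\min\{\delta(1+s)^5,(1+s)^{-q}\}$ for every $q$. This proves \eqref{dens1}. Likewise,
$$\Av\P(|y_j-a|\le\delta)\le C_q\min\{\delta e^a(1+e^a)^5,(1+e^a)^{-q}\}.$$
By H\"older's inequality and Lemma \ref{moments}, the average in \eqref{dens2} is at most a constant times the power $19/20$ of this quantity. Taking $q$ large proves \eqref{dens2}.
\end{proof}

The next lemma passes from a fixed energy to a typical fixed index.

\begin{lemma}\label{local}
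If $F:\R^m\to\R$ is bounded, Borel, and continuous outside a negligible set, then $\Av|\E F_j-\E\mathsf F_0|\to0$.
\end{lemma}
\begin{proof}
We can bound $F$ above and below by functions that are constants plus elements of $C_c^\infty$, and whose Palm expectations are arbitrarily close. So assume $F\in C_c^\infty(\R^m)$.

(1) Let $J=[n\gamma_{\min I},n\gamma_{\max I}]$ and $\Phi(z)=\sum_j\one_{[z,z+1)}(x_j)F_j$. By (b), $\sum_{j\in I}\E F_j=\int_J\E\Phi(z)\,\d z+o(N)$. Also by (b), the unfolding factors in $\Phi(z)$ may be replaced by $\varrho(z/n)$, at a cost $o(1)$. The variables $\Phi(z)$ are uniformly integrable by (a). Hence (c) and the definition of the Palm measure give $\E\Phi(z)=\varrho(z/n)\E\mathsf F_0+o(1)$, uniformly on $J$. Consequently,
\begin{equation}\label{avg}
\Av\E F_j\to\E\mathsf F_0\quad\text{for every bulk window.}
\end{equation}

(2) Let $\nu'$ be the ensemble with $n-1$ particles and the same $\omega$. Let $\bar\nu$ be the law obtained from $\nu$ by deleting a uniformly chosen particle. We claim that the relative entropy ${\rm Ent}(\bar\nu|\nu')$ is $O(\log n)$. For this computation, rescale to $\omega=1$ and leave the coordinates unordered. The partition function is Mehta's integral
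$$\mathcal Z_n=(2\pi)^{n/2}\prod_{k=1}^n\frac{(k\kappa)!}{\kappa!};$$
see \cite{Fo}. By exchangeability and Stirling's formula,
\begin{align*}
\beta\,\E\sum_{l<n}\log|x_{nl}|&=\frac{2\kappa}n\,\partial_\kappa\log\mathcal Z_n=n\kappa\log(n\kappa)-\frac{n\kappa}2+O(\log n),\\
\log(\mathcal Z_n/\mathcal Z_{n-1})&=n\kappa\log(n\kappa)-n\kappa+O(\log n).
\end{align*}
By homogeneity, $\E x_n^2=1+\kappa(n-1)$. The terms of order $n$ or larger therefore cancel in ${\rm Ent}(\nu|\nu'\otimes\mathcal N(0,n))$. This quantity is thus $O(\log n)$, and it dominates ${\rm Ent}(\bar\nu|\nu')$.

(3) For $|c_j|\le1$, regard $S=\sum_{j\in I}c_jF_j$ as a function of $n-1$ ordered particles. Let $U'$ be their energy. Since
\begin{equation}\label{dy}
\nabla y_j\cdot u=u[j,j+1],\qquad u\cdot(\Hess y_j)v=-u[j,j+1]\,v[j,j+1],
\end{equation}
we have $\pm\Hess S\le C\Hess U'$ and $\nabla S\cdot(\Hess U')^{-1}\nabla S\le CN$. Apply \eqref{BL} to the measures proportional to $e^{\theta S}\nu'$. For small $|\theta|$, this gives
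$$\log\E_{\nu'}e^{\theta(S-\E_{\nu'}S)}\le C\theta^2N .$$
The entropy inequality with $\theta=\sqrt{(\log n)/N}$ now yields $\E_{\bar\nu}|S-\E_{\nu'}S|\le C\sqrt{N\log n}$.

The rank of the deleted particle is independent of the ordered configuration. If it exceeds $\max I+m$, then $S=\sum c_jF_j$ in the original labels. If it is smaller than $\min I$, then $S=\sum c_jF_{j+1}+O(N/n)$. Both events have probability bounded away from zero. Choosing the signs $c_j$, we obtain
$$\Av|\E F_j-\E F_{j+1}|\le C\sqrt{(\log n)/N}.$$
So, on average over $j\in I$, the number $\E F_j$ is within $o(1)$ of the mean of $\E F_l$ over $j\le l\le j+N^{1/4}$. These shorter intervals are bulk windows, and \eqref{avg} completes the proof.
\end{proof}

\section{Gaussian fluctuations for smooth statistics}
We now prove Theorem \ref{main}(2). In the first three statements, $F\in C_c^\infty(\R^m)$ is fixed. Enlarging $I$ slightly gives another bulk window, and we do so without comment. We begin by using curvature to control the tail of the square function.

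\begin{lemma}\label{tail}
Let $S=\sum_{j\in I}c_jF_j$ with $|c_j|\le1$. Then $\Var(P_TS)\le CNT^{-1/2}$ for $T\ge1$.
\end{lemma}
\begin{proof}
By \eqref{dy}, $|\nabla S\cdot u|\le C\sum_j|u[j,j+1]|$, where $j$ runs over an enlargement of $I$. Let $r\le2n^{3/4}$ be a positive integer. Averaging the identity
$$u[j,j+1]=u[j,l]-(x_l-x_{j+1})\,u[j,j+1,l]$$
over $j+2\le l\le j+r+1$ gives
\begin{align*}
\sqrt r\,|u[j,j+1]|\le{}&\Big(\sum_{l>j+1}u[j,l]^2\Big)^{1/2}\\
&+(x_{j+r+1}-x_{j+1})\Big(\sum_{l>j+1}u[j,j+1,l]^2\Big)^{1/2}.
\end{align*}
Apply Lemma \ref{moments} on a window of length $O(N+r)$. It gives $\sum_j\E(x_{j+r+1}-x_{j+1})^2\le CNr^2$. By \eqref{Gamma} and Proposition \ref{curv}, polynomial fields thus satisfy
$$|\<\nabla S,u\>|\le C\sqrt N\big(r^{-1/2}\cE(u)^{1/2}+r^{1/2}\|Au\|\big).$$
Take $u=Q_tv$ and $r=\lceil\sqrt t\,\rceil$. The spectral theorem gives $\cE(u)\le\|v\|^2/t$ and $\|Au\|\le\|v\|/t$. Hence
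$$\|Q_t\nabla S\|\le C\sqrt N\,t^{-3/4},\qquad 1\le t\le n^{3/2}.$$
For larger $t$ the same bound holds, since $\|Q_t\nabla S\|\le C\sqrt Ne^{-\omega t}$. Now use \eqref{dual}.
\end{proof}

Put $d_L(j,k)=\min\{1,|j-k|/L\}$. Cut $\mathbb Z$ into blocks of length $L$ with a uniform random offset, and give the blocks independent uniform signs. The resulting coefficients $c_j$ satisfy $\E[c_jc_k]=1-d_L(j,k)$. Moreover, Lemma \ref{local} gives
\begin{equation}\label{fejer}
\sigma_L^2(F)=\lim_{n\to\infty}\frac1N\sum_{j,k\in I}(1-d_L(j,k))\Cov(F_j,F_k).
\end{equation}
This formula holds for every $F$ allowed in that lemma.

\begin{lemma}\label{variance}
Let $S=\sum_{j\in I}F_j$. The limits $\lim_{n}N^{-1}\Var(S)$ and $\sigma^2(F)=\lim_{L}\sigma_L^2(F)$ exist, and they are finite and equal.
\end{lemma}
\begin{proof}
For a set $B$ of labels, let $\one_B$ be the field equal to $\sum_{j\in B}e_j$ on the chamber. Put $q_t(j,k)=\<\one_{\{j\}},Q_t\one_{\{k\}}\>$. This matrix is nonnegative, with row sums at most $1$. We first show that, for fixed $L$,
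\begin{equation}\label{escape}
\limsup_{n\to\infty}\Av\sum_kd_L(j,k)q_t(j,k)\le C(1+t)L^{-1/2}.
\end{equation}

Let $B$ be an interval of $L$ labels meeting $I$. Define a Lipschitz field by
$$\chi_l=\min\{1,{\rm dist}(x_l,\{x_k:k\notin B\})\}.$$
For $l\in B$, put $\pi_l=\sum_{k\notin B}(1+x_{kl}^2)^{-1}$, and note that $\chi_l<1$ implies $\pi_l\ge1/2$. Also, $\chi[k,l]^2\le2(1+x_{kl}^2)^{-1}$. It follows that
$$|\chi-\one_B|^2+\Gamma(\chi)\le C\sum_{l\in B}\rho_l\pi_l .$$
Since $0\le1-Q_t\le\min\{1,tA\}$ as operators,
\begin{align*}
\<\one_B,Q_t\one_{B^c}\>&\le\<\one_B,(1-Q_t)\one_B\>\le2\|\chi-\one_B\|^2+2t\cE(\chi)\\
&\le C(1+t)\sum_{l\in B}\big(\E[\rho_l\pi_l]+\omega\big).
\end{align*}
Sum over $B$ and divide by $L$. Exactly $Ld_L(l,k)$ intervals of length $L$ contain $l$ and miss $k$. Splitting at $|x_{kl}|=r:=\sqrt L$ and using \eqref{count}, we have
$$\sum_k\frac{d_L(l,k)}{1+x_{kl}^2}\le\frac{2r\rho_{l,r}\rho_l}L+\frac{2\rho_{l,r}}r .$$
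Lemma \ref{moments} now gives \eqref{escape}.

By \eqref{HS},
$$\Cov(F_j,F_k)=\Cov(P_TF_j,P_TF_k)+\int_0^{2T}\<\nabla F_j,Q_t\nabla F_k\>\,\d t .$$
Multiply by $d_L(j,k)$ and sum over $j,k\in I$. The first term contributes $O(NT^{-1/2})$, by Lemma \ref{tail} applied with $c_j=1$ and with the random signs above. For the second term, $\nabla F_j$ is bounded componentwise by $C\one_{\{j,\dots,j+m\}}$, so \eqref{escape} applies. With \eqref{fejer}, we get
$$\limsup_{n\to\infty}\big|N^{-1}\Var(S)-\sigma_L^2(F)\big|\le CT^{-1/2}+CT^2L^{-1/2}.$$
Take $T=L^{1/5}$ and let $L\to\infty$.
\end{proof}

\begin{proposition}\label{smooth}
With $S=\sum_{j\in I}F_j$, the variable $X_n=N^{-1/2}(S-\E S)$ converges in distribution to $\mathcal N(0,\sigma^2(F))$.
\end{proposition}
\begin{proof}
(1) The function $S$ need not be smooth across the walls, so we first modify it. Put
$$V_j=\sum_{k=j}^{j+m}\sum_{l\ne k}x_{kl}^{-2},\qquad B_j(u)^2=\sum_{k=j}^{j+m}\sum_{l\ne k}u[k,l]^2 .$$
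Let $\zeta$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $R>0$, define
$$\tilde S=\sum_{j\in I}F_j\,\zeta(\log V_j-R).$$
The $j$th term vanishes near any point where one of $x_j,\dots,x_{j+m}$ meets another particle. Near any other point, it is a smooth function of the unordered coordinates. So $\tilde S$ is smooth on $\R^n$.

If $h$ is one of $y_j,\dots,y_{j+m-1},\log V_j$, direct differentiation gives
\begin{equation}\label{metric}
|\nabla h\cdot u|\le2B_j(u),\qquad|u\cdot(\Hess h)v|\le10B_j(u)B_j(v).
\end{equation}
Moreover, $\sum_jB_j(u)^2\le C\sum_{k<l}u[k,l]^2$. When $\log V_j\le R+1$, each of $x_j,\dots,x_{j+m}$ is at distance at least $e^{-(R+1)/2}$ from all other particles, and $V_j$ is bounded. Summing over these $j$ only, we therefore have $\sum_jB_j(u)^2\le C_R|u|^2$. It follows that
\begin{equation}\label{hess}
|\nabla\tilde S|^2\le C_RN,\qquad|(\Hess\tilde S)v|^2\le C_R\min\Big\{|v|^2,\sum_{k<l}v[k,l]^2\Big\}.
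\end{equation}
By \eqref{BL} and \eqref{metric},
$$N^{-1}\Var(S-\tilde S)\le C\Av\P(\log V_j\ge R).$$
We have $V_j\le C\sum_{k=j}^{j+m}(1+s_{k-1}^{-2}+s_k^{-2})\rho_k$. By Lemma \ref{moments} and \eqref{dens1}, the last probability tends to $0$ on average as $R\to\infty$, uniformly in $n$.

(2) Let $f=N^{-1/2}(\tilde S-\E\tilde S)$. For $\theta\in\R$, integration by parts gives
$$\E[(f-P_Tf)e^{{\rm i}\theta f}]={\rm i}\theta\,\E\Big[e^{{\rm i}\theta f}\int_0^T\nabla f\cdot\nabla P_tf\,\d t\Big].$$
The time integral has mean $\Var(f)-\E[fP_Tf]$. By \eqref{hess} and Proposition \ref{conc}, its standard deviation is at most $C_{R,T}N^{-1/2}$. Hence
$$\big|\E[fe^{{\rm i}\theta f}]-{\rm i}\theta\Var(f)\,\E e^{{\rm i}\theta f}\big|\le(1+|\theta|\,\|f\|_2)\|P_Tf\|_2+C_{R,T}|\theta|N^{-1/2}.$$
By Lemma \ref{tail}, $\|P_Tf\|_2\le CT^{-1/4}+\|f-X_n\|_2$. The left side is a Lipschitz function of $f$ on bounded subsets of $L^2$. Let $n\to\infty$, then $R,T\to\infty$, and use Lemma \ref{variance}. Since $(X_n)$ is bounded in $L^2$, the characteristic function $\varphi$ of any limit point satisfies $\varphi'(\theta)=-\sigma^2(F)\theta\varphi(\theta)$. This proves the proposition.
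\end{proof}

To enlarge the class of test functions, introduce the seminorm
$$\|F\|_*^2=\limsup_{n\to\infty}\ \sup_{|c_j|\le1}\ \frac1N\Var\Big(\sum_{j\in I}c_jF_j\Big).$$
Let $\mathcal G_m$ be the vector space of functions that satisfy the hypothesis of Lemma \ref{local} and are $\|\cdot\|_*$-limits of functions in $C_c^\infty(\R^m)$. The following theorem contains Theorem \ref{main}(2).

\begin{theorem}\label{closure}
If $F\in\mathcal G_m$, then $\sigma^2(F)=\lim_L\sigma^2_L(F)=\lim_nN^{-1}\Var(\sum_{j\in I}F_j)$, and $N^{-1/2}\sum_{j\in I}(F_j-\E F_j)$ converges in distribution to $\mathcal N(0,\sigma^2(F))$. The functions in Theorem \ref{main}(2) belong to $\mathcal G_m$.
\end{theorem}
\begin{proof}
By \eqref{fejer} and the random sign representation, $\sigma_L(F)\le\|F\|_*$ for every $L$. The first assertion therefore follows from Lemma \ref{variance} and Proposition \ref{smooth} by approximation.

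For $F$ as in Theorem \ref{main}(2), formulas \eqref{BL} and \eqref{dy} and Lemma \ref{local} give
$$\|F\|_*^2\le\frac m\beta\,\E|\nabla F(\log\mathsf s_1,\dots,\log\mathsf s_m)|^2 .$$
Apply this to $F-F^\varepsilon$, where $F^\varepsilon\in C_c^\infty$ is obtained by mollification and a smooth cut-off. The right side tends to $0$ by dominated convergence.
\end{proof}

\section{Gaussian fluctuations for the spacing distribution}
In this section we prove Theorem \ref{main}(1) and Corollary \ref{wigner}. For a bounded function $\psi$ on $\R$, write
$$X(\psi)=N^{-1/2}\sum_{j\in I}c_j\big(\psi(y_j)-\E\psi(y_j)\big).$$
Arbitrary coefficients $|c_j|\le1$ are allowed in the next lemma. After it, $c_j=1$.

\begin{lemma}\label{rough}
Let $0<\delta,\tau\le1$, and let $\psi$ be supported in $[a-\delta,a+\delta]$. If $\psi$ is bounded and Borel, then
\begin{equation}\label{r1}
\|X(\psi)\|_2^2\le C\delta^{9/10}e^{-|a|/2}\|\psi\|_\infty^2 .
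\end{equation}
If $\psi$ is smooth and $t=\tau e^{2a}$, then
\begin{equation}\label{r2}
\|P_tX(\psi')\|_2^2\le C\tau^{-1}\delta^{9/10}e^{-|a|/2}\|\psi\|_\infty^2 .
\end{equation}
\end{lemma}
\begin{proof}
Each $y_j$ has a density, so we may assume that $\psi$ is smooth. On the event $\Omega_j=\{|y_j-a|\le\delta\}$, the gap $x_{j+1}-x_j$ is comparable to $e^a$. Choose $g_0\in C_c^\infty(\R)$ equal to the identity on a sufficiently long interval $[0,C_0]$, and put $g(z)=e^ag_0(e^{-a}z)$. Then $Z=Z_g$ satisfies $Zy_j=1$ near $\Omega_j$.

Let $u$ be a polynomial field, $b=u[j,j+1]$ and $Z^*=-Z-D_g$. Integration by parts gives
\begin{equation}\label{ibp}
\E[\psi'(y_j)b]=\E[\psi(y_j)Z^*b],\qquad\E[\psi''(y_j)b]=\E[\psi(y_j)Z^*Z^*b].
\end{equation}
Here $Z^*Z^*b=Z^2b+2D_gZb+(ZD_g+D_g^2)b$, and
$$ZD_g=D_{gg'}-\sum_{l\ne j}g'(x_{lj})^2-\beta\sum_{k<l}\Big(\frac{g(x_{kj})-g(x_{lj})}{x_{kl}}\Big)^2-\omega\sum_lg(x_{lj})^2 .$$
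The Lipschitz constants of $g$ and $gg'$ do not depend on $a$. Lemma \ref{div} and \eqref{count} thus give $|D_g|+|ZD_g|\le C(1+e^a)^5\rho_j^2$.

Let $v=(g(x_{lj}))_l$, so that $|v|^2\le Ce^{2a}(1+e^a)^2\rho_j$. The same bound holds with $gg'$ in place of $g$. Near $\Omega_j$, we have
$$Zb=\frac{Zu_{j+1}-Zu_j}{x_{j+1}-x_j}-b,\qquad Z^2u_k=v\cdot(\Hess u_k)v+Z_{gg'}u_k .$$
Put $\Lambda_j=C(1+e^a)^{10}\rho_j^{10}$. We conclude that, on $\Omega_j$,
\begin{align*}
|Z^*b|&\le\Lambda_j\big(|b|+|\nabla u_j|+|\nabla u_{j+1}|\big),\\
|Z^*Z^*b|&\le\Lambda_j\Big(|b|+\sum_{k=j}^{j+1}\big(|\nabla u_k|+e^a\|\Hess u_k\|_{\rm HS}\big)\Big).
\end{align*}
Sum \eqref{ibp} over $j$, and apply the Cauchy--Schwarz inequality, \eqref{dens2} and Proposition \ref{curv}. With $\eta^2=C\delta^{9/10}e^{-|a|/2}\|\psi\|_\infty^2$, this gives
\begin{align*}
|\<\nabla X(\psi),u\>|&\le\eta\,\cE(u)^{1/2},\\
|\<\nabla X(\psi'),u\>|&\le\eta\big(\cE(u)^{1/2}+e^a\|Au\|\big).
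\end{align*}
Since $\|AQ_tu\|^2\le\cE(u)/t$, both assertions follow from \eqref{dual}.
\end{proof}

Fix a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ on $(-\infty,-1]$ and $\vartheta(z)+\vartheta(-z)=1$. For $\delta\in\{1,\frac12,\frac14,\dots\}$, set
$$\vartheta_{a,\delta}(y)=\vartheta\Big(\frac{y-a}\delta\Big),\qquad\xi_{n,\delta}(a)=X(\vartheta_{a,\delta}).$$

\begin{proposition}\label{chain}
For each $\delta$, the sequence $(\xi_{n,\delta})_n$ is tight in $C_0(\R)$, and
$$\limsup_{n\to\infty}\Big\|\sup_{a\in\R}|\xi_n(e^a)-\xi_{n,\delta}(a)|\Big\|_2\le C\delta^{3/40}.$$
\end{proposition}
\begin{proof}
(1) The function $\xi_{n,\delta}$ vanishes at $\pm\infty$. By \eqref{r1},
\begin{equation}\label{sob}
\E\int_\R e^{|a|/4}\big(|\xi_{n,\delta}'(a)|^2+|\xi_{n,\delta}''(a)|^2\big)\,\d a\le C_\delta .
\end{equation}
Tightness follows from the Arzel\`a--Ascoli theorem.

(2) Let $\delta\ge1/N$ and $Y=\xi_{n,\delta/2}-\xi_{n,\delta}$. The function $\vartheta(2z)-\vartheta(z)$ is odd and supported in $[-1,1]$. So it is the derivative of a smooth function $\Psi$ supported there. Thus both $Y(a)$ and $\delta Y'(a)$ have the form $X(\psi')$, where $\psi$ is supported in $[a-\delta,a+\delta]$, $|\psi|\le C\delta$ and $|\psi''|\le C/\delta$.

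Fix $k\in\mathbb Z$, let $a\in[k,k+1]$, and put $t=\delta^{7/4}e^{2k}$. Let $f$ be either $Y(a)$ or $\delta Y'(a)$. By \eqref{r2},
$$\|P_tf\|_2^2\le C\delta^{2+9/10-7/4}e^{-|k|/2}=C\delta^{23/20}e^{-|k|/2}.$$
Next, $|\nabla f|^2\le Ce^{-2k}\delta^{-2}\Pi$, where $\Pi=\Av\one_{\{|y_j-a|\le\delta\}}$. By \eqref{dens2} and \eqref{r1},
$$\E\Pi^2\le C(\delta^{9/5}+N^{-1}\delta^{9/10})e^{-|k|/2}\le C\delta^{9/5}e^{-|k|/2}.$$
Lemma \ref{L4} therefore gives
$$\|f-P_tf\|_4^4\le C\delta^{7/2-4+9/5}e^{-|k|/2}=C\delta^{13/10}e^{-|k|/2}.$$
For $p=2,4$ and $h\in C^1$, we have the elementary inequality
$$\sup_{[k,k+1]}|h|^p\le\frac C\delta\int_k^{k+1}(|h|^p+|\delta h'|^p).$$
Apply it to $P_tY$ with $p=2$, and to $Y-P_tY$ with $p=4$. We get
$$\Big\|\sup_{[k,k+1]}|Y|\Big\|_2\le C\delta^{3/40}e^{-|k|/8}.$$
Let $\delta_*\in[1/N,2/N)$ be dyadic. Summing over $k$ and over the dyadic scales yields
\begin{equation}\label{sumscales}
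\Big\|\sup_\R|\xi_{n,\delta_*}-\xi_{n,\delta}|\Big\|_2\le C\delta^{3/40},\qquad\delta\ge\delta_* .
\end{equation}

(3) We have $\vartheta_{a-\delta_*,\delta_*}\le\one_{(-\infty,a]}\le\vartheta_{a+\delta_*,\delta_*}$. Together with \eqref{dens2}, this gives
$$\sup_a|\xi_n(e^a)-\xi_{n,\delta}(a)|\le\sup_\R|\xi_{n,\delta_*}-\xi_{n,\delta}|+\delta_*\sup_\R|\xi_{n,\delta}'|+C\sqrt N\,\delta_*^{9/10}.$$
The last two terms tend to $0$ in $L^2$, by \eqref{sob}, and \eqref{sumscales} bounds the first.
\end{proof}

By \eqref{dens1} and Lemma \ref{local}, the law of $\mathsf s_0$ has no atoms. By Theorem \ref{closure}, $\vartheta_{a,\delta}\in\mathcal G_1$. By \eqref{r1}, $\|\one_{(-\infty,a]}-\vartheta_{a,\delta}\|_*^2\le C\delta^{9/10}$. Therefore
\begin{equation}\label{ind}
\one_{(-\infty,a]}\in\mathcal G_1,\qquad\sigma(\one_{(-\infty,a]})=\lim_{\delta\to0}\sigma(\vartheta_{a,\delta}).
\end{equation}

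\begin{lemma}\label{positive}
The pair $(\mathsf s_0,\mathsf s_1)$ has a density, and $\sigma(\one_{(-\infty,a]})>0$ for every $a\in\R$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{local} to a countable convergence-determining family of functions. This gives indices $j_n$ such that $(s_{j_n},s_{j_n+1})$ converges in law to $(\mathsf s_0,\mathsf s_1)$. These pairs are linear images of a log-concave measure, so the limit law is log-concave. In ${\rm Sine}_\beta$, arbitrarily long empty intervals have positive probability \cite{VV10}, and so do arbitrarily many points in a fixed interval \cite{HV}. Hence the support of $\mathsf s_0$, which is an interval, equals $[0,\infty)$.

Suppose that $(\mathsf s_0,\mathsf s_1)$ were supported on a line. Its two marginals coincide and have support $[0,\infty)$, so the line would be the diagonal. All the $\mathsf s_k$ would then be equal, and $\sigma_L^2(F)=L\Var(\mathsf F_0)$, contrary to Lemma \ref{variance}. Thus the pair has a log-concave density, which is positive and continuous in the interior of its support. This interior meets every line $\{e^a\}\times\R$.

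Let $p$ be the density of $(\log\mathsf s_0,\log\mathsf s_1)$. Choose $0\le h\in C_c^\infty(\R^2)$ with $h(a,\cdot)\not\equiv0$, supported in an open set that avoids $\R\times\{a\}$ and on which $p$ is positive and continuous. Define a field by
$$u_{j+1}=(x_{j+1}-x_j)\,h(y_j,y_{j+1}),\qquad j\in I,$$
with the other components zero. If $u_{j+1}\ne0$, then $x_{j+1}$ is separated from its neighbors by a fixed distance. So $u$ is Lipschitz, and $\cE(u)\le C\sum_{j\in I}\E\rho_{j+1}\le CN$.

Let $S=\sum_{j\in I}\vartheta_{a,\delta}(y_j)$. For small $\delta$ we have $\vartheta_{a,\delta}'(y_j)u_j=0$, and hence $\nabla S\cdot u=\sum_{j\in I}\vartheta_{a,\delta}'(y_j)h(y_j,y_{j+1})$. By \eqref{dual} and Lemma \ref{local},
$$C\sigma(\vartheta_{a,\delta})\ge\Big|\iint\vartheta_{a,\delta}'(y)\,h(y,y')\,p(y,y')\,\d y\,\d y'\Big|.$$
As $\delta\to0$, the right side tends to $\int h(a,y')p(a,y')\,\d y'>0$. Now use \eqref{ind}.
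\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By \eqref{ind}, Theorem \ref{closure} applies to all linear combinations of the functions $\one_{(-\infty,a]}$. This gives convergence of the finite-dimensional distributions, and the covariance formula follows by polarization. By Proposition \ref{chain}, $\xi_n$ is uniformly approximated in probability by tight sequences of continuous processes on $[0,\infty]$. So $(\xi_n)$ is tight, and its limit has continuous paths. Positivity of the variance is Lemma \ref{positive}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wigner}]
Let $t=n^{-1/8}$. We use two known results.

The first is the reverse heat flow \cite{EPRSY,ESY}, in the form given in \cite[Section 4]{Bo}. It provides a Wigner matrix $\tilde W$ such that the law of $W$ is within $O(n^{-2})$, in total variation, of the law of
$$e^{-t/2}\tilde W+(1-e^{-t})^{1/2}W^{\rm G},$$
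where $W^{\rm G}$ is an independent matrix from the Gaussian ensemble.

The second is \cite[Corollary 3.2]{Bo}. For each $\varepsilon>0$, the spectrum of this sum can be coupled with the Gaussian ensemble so that, with probability $1-O(n^{-2})$, all bulk gaps with equal indices differ by at most $n^{\varepsilon}/(n^2t)$.

Consequently, with probability $1-O(n^{-2})$, the unfolded spacings of $W$ satisfy $|s_j^W-s_j|\le\eta:=n^{-3/4}$ for all $j\in I$. On this event,
$$\one_{\{s_j\le s-\eta\}}\le\one_{\{s_j^W\le s\}}\le\one_{\{s_j\le s+\eta\}}\qquad\text{for all }s .$$
By \eqref{dens1}, the expected sums over $j\in I$ of these three terms differ by $O(N\eta^{9/10}+Nn^{-2})=o(\sqrt N)$, uniformly in $s$. The process built from $W$ therefore lies between $\xi_n((s-\eta)^+)-o(1)$ and $\xi_n(s+\eta)+o(1)$. The result follows from Theorem \ref{main}(1) and the continuity of $\xi^\beta$.
\end{proof}

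\section{Proof of Proposition \ref{curv}}
It remains to carry out the curvature computation. The new feature, compared with the case $\mathbb Z_2^d$ in \cite{LZ}, is the interaction between non-orthogonal roots. For fields, it adds up to one square for each triple of particles.

\begin{proof}[Proof of Proposition \ref{curv}]
Let $\cD_0=\Delta+\beta\sum_{i<j}x_{ij}^{-1}\partial_{ij}$. Then
$$\Delta_\kappa u_j=\cD_0u_j-\beta\sum_{l\ne j}\frac{u[j,l]}{x_{jl}} .$$
Polarize \eqref{Gamma}, and put $\Gamma_2(u)=\frac12\cD_0\Gamma(u)-\Gamma(u,\Delta_\kappa u)$. By homogeneity,
$$\tfrac12\cL\Gamma(u)-\Gamma(u,\cL u)=\Gamma_2(u)+\omega\Gamma(u).$$
Integration gives $\E\Gamma_2(u)\le\|\cL u\|^2\le\|Au\|^2$. It therefore suffices to bound $\Gamma_2(u)$ from below pointwise. Write $b_{ij}=u[i,j]$, and split $\Gamma_2(u)={\rm I}+{\rm II}$ according to the two sums in \eqref{Gamma}.

For the first part, Bochner's formula for $\cD_0$ reads
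$$\tfrac12\cD_0|\nabla u_k|^2-\nabla u_k\cdot\nabla\cD_0u_k=\|\Hess u_k\|_{\rm HS}^2+\beta\sum_{i<j}\frac{(\partial_{ij}u_k)^2}{x_{ij}^2}.$$
The difference part of $\Delta_\kappa$ contributes $\beta\sum_{i<j}\nabla(x_{ij}b_{ij})\cdot\nabla(b_{ij}/x_{ij})$. Expanding this product, we find
\begin{equation}\label{I}
{\rm I}=\sum_k\|\Hess u_k\|_{\rm HS}^2+\beta\sum_{i<j}\Big(|\nabla b_{ij}|^2+\frac{\sum_k(\partial_{ij}u_k)^2-2b_{ij}^2}{x_{ij}^2}\Big).
\end{equation}

For the second part, apply $\cD_0$ to $u_i-u_j=x_{ij}b_{ij}$. The terms $2\beta b_{ij}/x_{ij}$ coming from the drift and from the difference part cancel, and
$$(\Delta_\kappa u)[i,j]=\cD_0b_{ij}+\frac{2\partial_{ij}b_{ij}}{x_{ij}}+\frac\beta{x_{ij}}\sum_{l\ne i,j}\Big(\frac{b_{ij}-b_{il}}{x_{il}}-\frac{b_{ij}-b_{jl}}{x_{jl}}\Big).$$
We have $b_{il}-b_{ij}=x_{lj}u[i,j,l]$ and $b_{jl}-b_{ij}=x_{li}u[i,j,l]$. So the last term equals $\beta\sum_{l\neq i,j}u[i,j,l](x_{li}^{-1}+x_{lj}^{-1})$. Therefore
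\begin{align*}
{\rm II}={}&\beta\sum_{i<j}\Big(|\nabla b_{ij}|^2-\frac{2b_{ij}\partial_{ij}b_{ij}}{x_{ij}}\Big)\\
&-\beta^2\sum_{i<j}\sum_{l\ne i,j}b_{ij}\,u[i,j,l]\Big(\frac1{x_{li}}+\frac1{x_{lj}}\Big).
\end{align*}
Fix an unordered triple $\{i,j,l\}$. The quantity $b_{ij}+x_lu[i,j,l]$ is symmetric in the three indices. Summing over the three choices of $l$ in the triple, we have
$$\sum\Big(\frac1{x_{li}}+\frac1{x_{lj}}\Big)=0,\qquad\sum x_l\Big(\frac1{x_{li}}+\frac1{x_{lj}}\Big)=3 .$$
Hence
\begin{equation}\label{II}
{\rm II}=\beta\sum_{i<j}\Big(|\nabla b_{ij}|^2-\frac{2b_{ij}\partial_{ij}b_{ij}}{x_{ij}}\Big)+3\beta^2\sum_{i<j<l}u[i,j,l]^2 .
\end{equation}

Finally, $\partial_{ij}(u_i-u_j)=2b_{ij}+x_{ij}\partial_{ij}b_{ij}$, so that
$$\sum_k(\partial_{ij}u_k)^2\ge\tfrac12\big(\partial_{ij}(u_i-u_j)\big)^2\ge2b_{ij}^2+2x_{ij}b_{ij}\partial_{ij}b_{ij}.$$
Adding \eqref{I} and \eqref{II}, we conclude that
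$$\Gamma_2(u)\ge\sum_k\|\Hess u_k\|_{\rm HS}^2+2\beta\sum_{i<j}|\nabla b_{ij}|^2+3\beta^2\sum_{i<j<l}u[i,j,l]^2 ,$$
which proves the proposition.
\end{proof}

\end{document}
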